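\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\e}{\varepsilon}
\newcommand{\ue}{u^{\varepsilon}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}
\newtheorem{Example}{Example}

\begin{document}

\title[Wave propagation below the cost of time stepping]{Wave propagation in arbitrary heterogeneous media at a cost below that of time stepping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A wave in a medium which varies on a scale $\e$ can always be computed by time stepping on a grid that resolves the medium, at a cost of order $\e^{-d-1}$. Multiscale methods reduce this cost if the medium has a special structure, or if the wave is long compared to $\e$. We show that the cost can be reduced by a power of $\e$ also when neither is the case.

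In two dimensions, we prove that a wave in an arbitrary medium on an $n\times n$ grid can be advanced over $n$ time steps, with error $\delta$, in $n^{3-c}\log^{O(1)}(n/\delta)$ bit operations, where $c>0$ is an absolute constant. In every dimension $d\ge2$, we prove that $n$ steps of the leap-frog scheme with arbitrary positive coefficients can be carried out exactly in $O(n^{d+1-c_d})$ arithmetic operations, where $c_d>0$. The method marches in space, so that many time levels are treated by one fast matrix product. We also show that the two-dimensional problem contains matrix multiplication, so that the use of fast matrix products cannot be avoided.
\end{abstract}

\maketitle

\section{Introduction}
Our model problem is the wave equation
\begin{align}\label{Eqn_Main}
\partial_{tt}\ue(t,x)&=\nabla\cdot\big(A^\e(x)\nabla\ue(t,x)\big)\quad\text{in }(0,T]\times\R^d,\\
\ue(0,x)&=u_0(x),\qquad \partial_t\ue(0,x)=u_1(x),\nonumber
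\end{align}
where $T=O(1)$ and the data are supported in the unit ball. The coefficient $A^\e$ is symmetric, with $c_1I\le A^\e\le c_2I$ for two positive constants, and $\e\ll1$ is the smallest length on which it varies. No periodicity, stationarity or separation of scales is assumed, and the data may oscillate on the scale $\e$ as well.

A direct numerical simulation of \eqref{Eqn_Main} needs at least $n\approx1/\e$ grid points in each direction, and the CFL condition then forces about $n$ time steps. The cost is therefore of order $n^{d+1}$, although the medium, the data and the solution at time $T$ are described by only $O(n^d)$ numbers. It is natural to ask if the extra factor $n$ belongs to the problem or only to the method. The known ways of removing it are of two kinds.

The first kind gives up the short waves. For periodic and locally periodic coefficients, homogenization theory \cite{BLP} provides an effective equation for the coarse part of $\ue$. The heterogeneous multiscale method (HMM) \cite{EE,EHR} recovers this equation from small local simulations. Arjmand and Runborg \cite{AR} estimated its upscaling error in locally periodic media, and pointed to general non-periodic media as the case that remains; see \cite{RRA} for a recent development. Methods based on harmonic coordinates \cite{OZ} or on localized orthogonal decomposition \cite{AH,KKMW} allow general coefficients. Their savings still come from the assumption that the data contain only frequencies far below $1/\e$.

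The second kind keeps the short waves and restricts the medium. Large time steps, by compression of the solution operator, go back to Engquist, Osher and Zhong \cite{EOZ}. They were developed for waves by Stolk \cite{Stolk} and, under the name of time upscaling, by Demanet and Ying \cite{DY1,DY2}. These algorithms use geometrical optics, and need a medium which is smooth on a scale much larger than the wavelength. For stencils with coefficients that are constant in space, many steps can be combined by the fast Fourier transform \cite{Ahmad,Gregory}. None of this applies when waves of length $\e$ are scattered strongly by an irregular medium on the same scale. To our knowledge, no algorithm with an exponent smaller than $d+1$ has been known for that problem in any dimension $d\ge2$.

In the present work we give such an algorithm. It computes the full fine-scale solution, and it uses only that the equation is linear, local and independent of time. In two dimensions the saving holds for the number of bit operations, with all rounding errors and all precomputations included. In higher dimensions we prove it for the number of arithmetic operations. The results are asymptotic, and we do not claim that the algorithm is competitive on grids of practical size.

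The starting point is the marching method for elliptic problems of Bank and Rose \cite{BR,Bank}, in which the equation is solved plane by plane from guessed boundary values. In the elliptic case the matrix which corrects the guess is dense, and marching is exponentially unstable. Our first observation is that, for a short block of time levels of an evolution problem, the correction matrix is banded, with a bandwidth independent of the distance marched. The second is that, after a suitable change of the problem, its entries also have a length in bits independent of that distance. The extra digits required by the instability can then be absorbed by the fast products of thin matrices due to Coppersmith \cite{Cop}. We also borrow the reduction to local modes from component mode synthesis \cite{CB}, and the use of a small artificial parameter from approximate matrix multiplication \cite{Bini}.

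The marching method is described in Section \ref{Sec_March}, and the results are stated in Section \ref{Sec_Main}. Section \ref{Sec_Analysis} contains the proofs of the two upper bounds. After the conclusion in Section \ref{Sec_Concl}, an appendix treats the continuous problem and the lower bound.

\section{Marching in space}\label{Sec_March}
We write a sequence of time levels $y^0,y^1,\dots$ as a formal power series $y=\sum_ty^tw^t$. Let $r\ge1$, let $m$ be a multiple of $r$, and let $\Sigma$ be a slab in $\mathbb Z^d$, that is, the product of $\{1,\dots,m\}$ and a box in $\mathbb Z^{d-1}$. The sites with $x_1=j$ form \emph{plane} $j$, and the directions $x_2,\dots,x_d$ are called transverse. A \emph{marching system} for the series $y_x$, with coefficients in $\C^W$, has the form
\begin{equation}\label{Eqn_March}
\begin{aligned}
a_x\,y_{x+re_1}&=y_x-w\sum_{x'\in\Sigma}\cN_{xx'}(w)\,y_{x'}-f_x, &&x\in\Sigma,\\
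y_x&=0,&&m<x_1\le m+r.
\end{aligned}
\end{equation}
Here $f_x$ is a given series, $a_x$ is an invertible $W\times W$ matrix independent of $w$, and $\cN_{xx'}$ is a matrix power series such that
\begin{equation}\label{Eqn_Range}
\cN_{xx'}=0\quad\text{unless}\quad|x-x'|_\infty\le r\ \text{ and }\ x_1'<x_1+r .
\end{equation}

Time stepping solves \eqref{Eqn_March} level by level. We proceed plane by plane instead. Let $h$ be a guess for $y$ on the planes $1,\dots,r$. By \eqref{Eqn_Range}, the first line of \eqref{Eqn_March} determines $y$ on the planes $r+1,\dots,m+r$, one after the other. We call this a \emph{sweep}. Its result on the last $r$ planes, renumbered as $1,\dots,r$, is the \emph{defect}. The defect is an affine function of the guess, with linear part $P(w)=\sum_kP_kw^k$, and the second line of \eqref{Eqn_March} says that it should vanish.

\begin{Lemma}\label{Lemma_Paths}
The matrix $P_0$ is block diagonal and invertible, and $P_0=I$ if $a_x=I$ for all $x$. The matrix $P_k$ only couples sites at transverse distance at most $rk$. In particular, \eqref{Eqn_March} has a unique solution.
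\end{Lemma}
\begin{proof}
By repeated substitution, the result of a sweep is a sum over paths. A path starts from a value of $h$, or from the value $-a_x^{-1}f_x$ at $x+re_1$, and has two kinds of steps. A \emph{free} step goes from $x$ to $x+re_1$ and has weight $a_x^{-1}$. A \emph{scattering} step goes from $x'$ to $x+re_1$ and has weight $-wa_x^{-1}\cN_{xx'}(w)$. Every step increases the first coordinate. A path which contributes to $P_k$ has at most $k$ scattering steps, and only these move in the transverse directions, by at most $r$ each. The only path from $x$ which contributes to $P_0$ consists of $m/r$ free steps. Hence $P_0$, and therefore the series $P(w)$, is invertible.
\end{proof}

Suppose that the solution is known on the levels $t<\tau$. The next \emph{block} of levels $\tau\le t<\tau+L$ is computed as follows.
\begin{enumerate}
\item Sweep the block with the guess $h^t=0$ on these levels, and record the defects $\rho^t$.
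\item Solve, by forward substitution, the banded triangular system
\begin{equation}\label{Eqn_Shoot}
\sum_{k=0}^{t-\tau}P_kh^{t-k}=-\rho^t,\qquad\tau\le t<\tau+L .
\end{equation}
\item Sweep the block again, with the values $h^t$ just found.
\end{enumerate}
By linearity the defect of the second sweep vanishes, so this sweep produces the exact solution. In a sweep the same matrices act on all $L$ levels at once, and these levels become the columns of a matrix product. Only \eqref{Eqn_Shoot} is sequential in time, and it involves just $r$ of the $m$ planes.

\begin{Remark}\label{Remark_Probe}
The matrices $P_0,\dots,P_{L-1}$ are the same for all blocks. They are obtained from $rW(2rL+1)^{d-1}$ sweeps of $L$ levels with $f=0$. In each of these, $h$ is independent of $w$. It equals a fixed coordinate vector on those sites of one plane whose transverse coordinates lie in a fixed residue class modulo $2rL+1$, and it vanishes elsewhere. By Lemma \ref{Lemma_Paths}, the responses to these sites have disjoint supports.
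\end{Remark}

\section{The main result}\label{Sec_Main}
Let $\cG=\{1,\dots,n\}^d$. We consider grid functions on $\cG$ with $n_0$ components, and denote the Euclidean norm by $|\cdot|$ and the operator norm by $\|\cdot\|$. A matrix $H=(H_{xx'})$ acting on grid functions has \emph{range} $r_0$ if $H_{xx'}=0$ for $|x-x'|_\infty>r_0$. Bit operations are counted on a random access machine, and all algorithms are deterministic.

\begin{Theorem}\label{Thm_Main}
There is an absolute constant $c>0$ such that the following holds for $d=2$ and any fixed $r_0$ and $n_0$. Let $H$ be a real symmetric matrix of range $r_0$ with $\|H\|\le1$, and let $v$ be a real grid function with $|v|\le1$. Let $F$ be a real polynomial of degree at most $n$ with $|F|\le1$ on $[-2,2]$, and let $0<\delta<1/2$. Then a grid function $\tilde u$ with
\[
|\tilde u-F(H)v|\le\delta
\]
can be computed in $O\big(n^{3-c}\log^{O(1)}(n/\delta)\big)$ bit operations. The input consists of the leading $O(\log(n/\delta))$ bits of the entries of $H$ and $v$, and of the Chebyshev coefficients of $F$ on $[-2,2]$.
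\end{Theorem}

\begin{Example}\label{Ex_Leapfrog}
Assign arbitrary nonnegative weights to the edges of $\cG$, and let $D$ be the weighted difference operator from sites to edges. The five-point leap-frog scheme for a medium initially at rest is
\[
u^{t+1}=(2-D^TD)u^t-u^{t-1},\qquad u^1=(1-\tfrac12D^TD)u^0 .
\]
Suppose that $\|D\|\le1$, which is half of the stability limit, and put
$H=\left(\begin{smallmatrix}0&D^T\\D&0\end{smallmatrix}\right)$. Then $(u^t,0)=F(H)(u^0,0)$, where $F(\lambda)=T_t(1-\lambda^2/2)$ and $T_t$ is the Chebyshev polynomial. This $F$ has degree $2t$ and is bounded by one on $[-2,2]$. Hence Theorem \ref{Thm_Main} applies to $u^t$ for $t=O(n)$, and to weighted time averages such as those in the upscaling step of HMM. There is no condition on the contrast or on the geometry of the medium. Variable density, anisotropy and elastic waves lead to matrices of the same kind.
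\end{Example}

The constant $c$ does not depend on the range. We may therefore use schemes of arbitrarily high order, which gives the following statement about \eqref{Eqn_Main}.

\begin{Corollary}\label{Cor_PDE}
Let $d=2$, and suppose that for every multi-index $\alpha$
\[
\|\partial^\alpha A^\e\|_{L^\infty}+\|\partial^\alpha\nabla u_0\|_{L^2}+\|\partial^\alpha u_1\|_{L^2}\le C_\alpha\e^{-|\alpha|}.
\]
Suppose also that point values of $A^\e$, $\nabla u_0$ and $u_1$ can be evaluated to $j$ bits in $(j+\log(1/\e))^{O(1)}$ bit operations. Then, for every fixed $q$, the values of $\partial_t\ue(T)$ and $\nabla\ue(T)$ on a grid of mesh size at most $\e$ can be computed, with error $O(\e^q)$ in the discrete $L^2$ norm, in $O(\e^{-3+c/2})$ bit operations.
\end{Corollary}

In a general dimension we have the following exact result.

\begin{Theorem}\label{Thm_Exact}
For every $d\ge2$ there is $c_d>0$ such that the following holds for any fixed $r$ and $n_0$. Let $M$ be a real matrix of range $r$. For $x,x'\in\cG$ with $x_1'=x_1+r$, assume that $M_{xx'}$ is invertible if $x'=x+re_1$, and zero otherwise. Then the solution $u^n$ of
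\begin{equation}\label{Eqn_Leapfrog}
u^{t+1}=Mu^t-u^{t-1},\qquad u^0,u^1\text{ given},
\end{equation}
can be computed exactly in $O(n^{d+1-c_d})$ arithmetic operations. One can take $c_2=0.135$ and $c_3=0.027$.
\end{Theorem}

\begin{Remark}
The hypothesis holds, with $r=1$, for the standard $(2d+1)$-point scheme with arbitrary positive edge weights and densities. Any stencil of range $r-1$ satisfies it after an arbitrarily small multiple of the identity is added at the offset $re_1$, and the operation count does not depend on this multiple. The intermediate numbers may be exponentially large in $n$, so Theorem \ref{Thm_Exact} is not a statement about floating point arithmetic. It does save bit operations when the exact solution is wanted, see Remark \ref{Remark_Integers}.
\end{Remark}

Both algorithms call fast matrix multiplication. The last theorem shows that any improvement of the exponent $3$ in the setting of Theorem \ref{Thm_Main} must contain a fast matrix multiplication algorithm.

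\begin{Theorem}\label{Thm_Lower}
Let $\sigma\ge2$. Suppose that the problem in Theorem \ref{Thm_Main}, with $r_0=n_0=1$ and $\delta=n^{-5}$, can be solved in $O(n^\sigma)$ bit operations. Then the integer product of two $N\times N$ matrices of zeros and ones can be computed in $O(N^\sigma\log^{O(1)}N)$ bit operations.
\end{Theorem}

\section{Analysis}\label{Sec_Analysis}
\subsection{Simplifications}
Subsections \ref{Sub_Thin}--\ref{Sub_MainProof} are devoted to Theorem \ref{Thm_Main}. Constants in $O(\cdot)$ may depend on $r_0$ and $n_0$, but exponents written as $O(1)$ are absolute. Put
\[
\ell=\lceil\log_2(1/\delta)+C_0\log_2n\rceil .
\]
A quantity is called \emph{negligible} if its size is at most $n^{O(1)}2^{-\ell}$, with an exponent that does not depend on $C_0$. We take $C_0$ so large that the final negligible error is below $\delta$. We write $X\lesssim Y$ for $X=O(\ell^{O(1)}Y)$. We may assume that $n$ is large and that $\ell\le n$. Indeed, the Chebyshev recurrence costs $\lesssim n^3$, which is $\lesssim n^2$ if $\ell>n$.

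A \emph{$j$-bit number} is a complex number whose real and imaginary parts are multiples of $2^{-j}$ of modulus at most $2^j$. After a rescaling by $1-O(n2^{-\ell})$ and a symmetric rounding, we may assume that $H$ and $v$ consist of $\ell$-bit numbers and still have norm at most one. The change in $F(H)v$ is negligible, since $\|T_j(X)-T_j(X')\|\le j^2\|X-X'\|$ for symmetric contractions $X,X'$.

We use two standard facts. First, if a function is analytic and bounded by $C$ inside the Bernstein ellipse with parameter $\varrho>1$, then its Chebyshev interpolant of degree $j$ has error at most $4C\varrho^{-j}/(\varrho-1)$ on $[-1,1]$, see \cite[Theorem 8.2]{Tref}. Second, the eigenvalues and an orthonormal eigenbasis of a symmetric rational matrix can be approximated to $j$ bits in time polynomial in $j$ and the length of the input. For instance, one isolates the distinct roots of the characteristic polynomial, forms the spectral projections by Lagrange interpolation, and factors them by the pivoted Cholesky method.

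\subsection{Outline of the analysis}
\begin{itemize}
\item[Step 1.] \emph{Thin products.} A dense $W\times W$ matrix can be applied to $W^{1/6}$ vectors at almost the cost of reading it. The vectors may equally well be the digits of a few long vectors.
\item[Step 2.] \emph{Marching on a network.} We consider time stepping on a planar network with large dense blocks. A small artificial coupling turns it into a marching system, which we solve in exact arithmetic. By Step 1, a block of $L$ steps then costs little more than one step.
\item[Step 3.] \emph{Frequency windows.} The spectrum of $H$ is cut into $O(b)$ windows. In each window, $F(H)$ is a polynomial of degree about $n/b$ in a unitary matrix.
\item[Step 4.] \emph{Local reduction.} In each window, this unitary matrix is reduced to a network with one node for each $b\times b$ cell and with $W\approx b$. Plain time stepping on all these networks would again cost about $n^3$.
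\item[Step 5.] \emph{The main proof.} Step 2 is applied to the networks from Step 4, and $b$ is chosen as a small power of $n$.
\end{itemize}

\subsection{Thin products}\label{Sub_Thin}
Coppersmith \cite{Cop} proved that an $N\times N$ matrix can be multiplied by an $N\times N^{0.172}$ matrix by a bilinear algorithm with $O(N^2\log^2N)$ multiplications. We need the following weaker consequence.

\begin{Lemma}\label{Lemma_Thin}
Let $\log W=O(\ell)$, $1\le j'\le j$ and $Lj\lesssim W^{1/6}$. The product of a $W\times W$ matrix of $O(j'\ell)$-bit numbers and a $W\times L$ matrix of $O(j\ell)$-bit numbers can be computed exactly in $\lesssim j'W^{2+1/60}$ bit operations.
\end{Lemma}
\begin{proof}
Since $1/6<0.172$, there are a fixed integer $q\ge2$ and a bilinear algorithm with rational coefficients which multiplies a $q^6\times q^6$ matrix by a $q^6\times q$ matrix with at most $q^{12.1}$ multiplications. Clear its denominators and apply it recursively, to a depth $O(\log W)$. This multiplies a $W\times W$ by a $W\times\lceil W^{1/6}\rceil$ integer matrix in $O(W^{2+1/60})$ integer operations, and the integers grow by only $O(\log W)$ bits.

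Now expand all entries in the base $2^\ell$. The first factor becomes a combination of $O(j')$ matrices of digits. The second becomes one matrix of digits with $O(Lj)$ columns, which we divide into $\lesssim1$ groups of at most $\lceil W^{1/6}\rceil$ columns. This gives $\lesssim j'$ products of the above kind. The shifts and additions which assemble the result cost $\lesssim j'WLj\lesssim j'W^{7/6}$.
\end{proof}

\subsection{Marching on a network}
A \emph{network} has nodes $x\in\{1,\dots,n'\}^2$, with $n'\le n$. Each node carries a state $s_x\in\C^{n_x}$ and a port variable $g_x\in\C^W$. One time step is given by
\begin{equation}\label{Eqn_Network}
g^t=Es^t,\qquad s^{t+1}=\Lambda s^t+Bg^t,\qquad\text{that is,}\qquad \cV=\Lambda+BE .
\end{equation}
Here $\Lambda$ is diagonal, $B$ is block diagonal with blocks $B_x$ of size $n_x\times W$, and the blocks $E_{xx'}$ vanish unless $|x-x'|_\infty<r$, where $r=O(\ell)$. We require that the entries of $\Lambda,B,E$ are $\ell$-bit numbers, that these entries and the numbers $W$ and $n_x$ are bounded by $n^{O(1)}$, and that $\|\cV\|$ exceeds one by at most a negligible amount.

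A plain step costs about $W\sum_xn_x$ operations. The next lemma is the core of the proof.

\begin{Lemma}\label{Lemma_Network}
Let $L^{30}\le W$, $L^4\le n'$ and $L\le K\le n^{O(1)}$. For any state $s^0$ of $\ell$-bit numbers with $|s^0|\le2$, all the states $\cV^ts^0$, $0\le t\le K$, can be computed with negligible errors in
\[
\lesssim\Big(\frac KL+LW\Big)\,W^{1+1/60}\sum_x(n_x+W)
\]
bit operations.
\end{Lemma}
\begin{proof}
We compute $L$ steps at a time, and round the result to $\ell$-bit numbers. Since $\|\cV\|^K\le2$, it is enough that each such block has a negligible error. We describe the first block.

\emph{Slabs.} Put $m=4rL^4$. Cover the network by slabs of $m$ planes, shifted by $m/2$ from each other, so that their central halves partition it. Nodes outside the network are given $n_x=0$. As $m\lesssim n'$, the slabs contain $\lesssim(n')^2$ nodes in total. One step moves information by less than $r$ planes, and $rL\le m/4$. In the central half of a slab $\Sigma$, the first $L$ iterates therefore agree with those of the compression of $\cV$ to $\Sigma$. This compression has the form \eqref{Eqn_Network}, and its norm is at most $\|\cV\|$. From now on we work in one slab.

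\emph{Artificial coupling.} Let $\kappa=2^{-\ell}$ and $(Sg)_x=g_{x+re_1}$, with $g=0$ outside $\Sigma$. We replace \eqref{Eqn_Network} by
\begin{equation}\label{Eqn_Perturbed}
g^t=\kappa^rSg^t+Es^t,\qquad s^{t+1}=\Lambda s^t+Bg^t .
\end{equation}
The step matrix changes by $B\big((I-\kappa^rS)^{-1}-I\big)E$, which is negligible. We will solve \eqref{Eqn_Perturbed} \emph{exactly}, so the instability of marching introduces no error.

In terms of power series, the second equation reads $s=(I-w\Lambda)^{-1}(s^0+wBg)$. Insert this into the first, and put $y_x=\kappa^{x_1}g_x$. The result is the marching system \eqref{Eqn_March} with $a_x=I$ and
\begin{align*}
\cN_{xx'}(w)&=\kappa^{x_1-x_1'}E_{xx'}(I-w\Lambda_{x'})^{-1}B_{x'},\\
f_x&=\kappa^{x_1}\sum_{x'}E_{xx'}(I-w\Lambda_{x'})^{-1}s^0_{x'} .
\end{align*}

\emph{Lengths of the numbers.} The coefficient of $w^j$ in $w\cN_{xx'}$ consists of $O(r\ell j)$-bit numbers, because $|x_1-x_1'|<r$. Consider the paths in the proof of Lemma \ref{Lemma_Paths} which contribute to the order $w^k$, where $1\le k<L$. Their free steps have weight $I$. A path from a given node to a given plane is determined by three pieces of data for each of its at most $k$ scattering steps: the number of free steps before it, its displacement, and its power of $w$. There are thus at most $(O(mr^2L))^k=2^{O(\ell k)}$ such paths, and each has a weight consisting of $O(r\ell k)$-bit numbers. It follows that
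\begin{equation}\label{Eqn_ShortP}
P_k\text{ consists of }O(r\ell k)\text{-bit numbers}.
\end{equation}
The important point is that this length is not proportional to $m$. Since $P_0=I$, the Neumann series gives the same bound for the coefficient of $w^k$ in $P^{-1}$. The first $L$ coefficients of $f_x$ are $O(\ell m)$-bit numbers, and $rL\le m$. By the path expansion, the same is then true of all values in the first sweep, of the solution $h$ of \eqref{Eqn_Shoot}, and of all values in the second sweep.

\emph{Cost of a sweep.} As soon as the $L$ levels of $y_x$ are known, we compute
\[
\zeta_x=(I-w\Lambda_x)^{-1}\big(\kappa^{x_1}s_x^0+wB_xy_x\big)\mod w^{L+1}.
\]
The sweep is continued by
\[
y_{x+re_1}=y_x-\sum_{x'}\kappa^{x_1-x_1'}E_{xx'}\zeta_{x'}\mod w^L,
\]
where only nodes with $x_1'<x_1+r$ occur. Each block $B_x$ or $E_{xx'}$ is used once, on $L$ vectors of $O(\ell m)$-bit numbers, and $Lm=4rL^5\lesssim W^{1/6}$. Cut these blocks into $W\times W$ pieces and apply Lemma \ref{Lemma_Thin} with $j'=1$ and $j=m$. The products which involve $B_x$ or $\zeta_x$ cost $\lesssim(n_x+W)W^{1+1/60}$. The division by $I-w\Lambda_x$ consists of $n_x$ scalar recurrences, and costs $\lesssim n_xLm\lesssim n_xW$. In the second sweep, $\kappa^{-x_1}\zeta_x$ contains the desired states $s_x^0,\dots,s_x^L$.

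\emph{Cost of the correction.} The system \eqref{Eqn_Shoot} requires $O(L^2)$ products of a matrix $P_k$ and a vector. By Lemma \ref{Lemma_Paths}, $P_k$ has $O(r^2L)$ nonzero blocks for each node in the first $r$ planes. By \eqref{Eqn_ShortP}, Lemma \ref{Lemma_Thin} applies to each block with $j'=rL$ and $j=m$. The cost is $\lesssim L^4W^{2+1/60}$ for each node in the first $r$ planes. These nodes form the fraction $r/m<L^{-4}$ of the slab, so the cost is $\lesssim W^{2+1/60}$ for each node of the slab.

Altogether, one block costs $\lesssim W^{1+1/60}\sum_x(n_x+W)$, and there are $O(K/L)$ blocks. By Remark \ref{Remark_Probe}, the matrices $P_k$ are found beforehand by $\lesssim LW$ further sweeps.
\end{proof}

\subsection{Frequency windows}
Let $b$ be an integer with $4\le b\le n^{1/2}$. For $|k|\le2b$ put
\[
\lambda_k=\frac k{2b},\qquad z_k=\lambda_k+\frac ib,\qquad V_k=(H-\bar z_k)(H-z_k)^{-1},
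\]
and let $\Pi_k$ be the spectral projection of $H$ for the window $|\lambda-\lambda_k|\le1/(2b)$. The matrix $V_k$ is unitary, and its inverse is its complex conjugate.

\begin{Lemma}\label{Lemma_Windows}
There are an integer $K$ with $n/b\le K\lesssim n/b$, real grid functions $v_k$ with $|v_k|\le1$, and numbers $|\alpha_{kt}|\le4$, such that
\[
v_k-\Pi_kv_k\qquad\text{and}\qquad F(H)v-\operatorname{Re}\sum_{k}\sum_{t=0}^K\alpha_{kt}V_k^tv_k
\]
are negligible. The $v_k$ and $\alpha_{kt}$ can be computed with negligible errors in $\lesssim n^2b^{O(1)}$ bit operations.
\end{Lemma}
\begin{proof}
Let $K_1=32b^2\ell$. Assign each $j\in\{0,\dots,K_1\}$ to an index $k$ for which $\lambda_k$ is nearest to $2j/K_1-1$, and put
\[
\phi_k(\lambda)=\sum_{j\text{ assigned to }k}\binom{K_1}j\Big(\frac{1+\lambda}2\Big)^j\Big(\frac{1-\lambda}2\Big)^{K_1-j},\qquad v_k=\phi_k(H)v .
\]
On $[-1,1]$ the $\phi_k$ are nonnegative and sum to one. By Hoeffding's inequality, $\phi_k\le2e^{-\ell}$ outside window $k$. Hence $v=\sum_kv_k$, and $v_k-\Pi_kv_k$ is negligible. Since $K_1\lesssim b^2$, the $v_k$ can be computed directly within the stated cost.

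Fix $k$ and put $\xi=b(\lambda-\lambda_k)$, so that the window is $|\xi|\le1/2$. By Bernstein's inequality for the growth of a polynomial bounded on $[-2,2]$, we have $|F(\lambda_k+\xi/b)|\le e^{O(n/b)}$ for complex $|\xi|\le2$. This function of $\xi$ therefore has a Chebyshev interpolant $p$, of degree $K_0=O(n/b+\ell)$, with error at most $2^{-\ell}$ on $[-1,1]$. In particular $|p|\le2$ there.

The eigenvalue of $V_k$ which corresponds to $\lambda$ is $(\xi+i)/(\xi-i)$, with imaginary part $X=2\xi/(1+\xi^2)$. On the window we have
\[
|X|\le\tfrac45,\qquad\xi=\frac{1-\sqrt{1-X^2}}X .
\]
The last function has nonnegative Taylor coefficients with sum one. Its Taylor polynomial $\chi$ of degree $4\ell$ thus maps $[-1,1]$ into itself, and $|\chi(X)-\xi|\le(4/5)^{4\ell}\le2^{-\ell}$ on the window. By Markov's inequality $|p'|\le2K_0^2$. Hence $p(\chi(X))-F(\lambda)$ is negligible on the window.

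Now $p(\chi(\sin\vartheta))$ is a real trigonometric polynomial of degree at most $K=4\ell K_0$, bounded by $2$. We write it as $\operatorname{Re}\sum_{t=0}^K\alpha_{kt}e^{it\vartheta}$ with $|\alpha_{kt}|\le4$. Since $H$ and $v_k$ are real, the second claim follows. The $\alpha_{kt}$ are obtained from $K_0+1$ values of $F$ and two discrete Fourier transforms. Evaluated directly, with $O(\ell)$-bit numbers, these cost $\lesssim n^2$ for each $k$.
\end{proof}

\subsection{Local reduction}
Divide $\cG$ into cells of $b\times b$ sites, with smaller cells allowed at the boundary. They are indexed by $x\in\{1,\dots,n'\}^2$, where $n'=\lceil n/b\rceil$. A matrix is now called block diagonal if it does not couple different cells.

\begin{Lemma}\label{Lemma_Reduction}
Let $W=4r_0n_0(\ell+1)b$. For each $k$ there are a real block diagonal matrix $Q_k$ with $\|Q_k\|\le1$, and a network $\cV_k$ with port dimension $W$ and state dimensions $n_{x,k}$, such that
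\[
\|(I-Q_kQ_k^T)\Pi_k\|\qquad\text{and}\qquad\|\cV_k-Q_k^TV_kQ_k\|
\]
are negligible, and
\begin{equation}\label{Eqn_TotalSize}
\sum_k\sum_x(n_{x,k}+W)\lesssim n^2 .
\end{equation}
The networks, and the $Q_k$ up to negligible errors, can be computed in $\lesssim n^2b^{O(1)}$ bit operations.
\end{Lemma}
\begin{proof}
Write $H=H_0+J$, where $H_0$ is the block diagonal part, so that $\|H_0\|\le1$ and $\|J\|\le2$. Let $\Gamma$ be the inclusion of the coordinates at sites within distance $r_0$ of another cell. It has at most $4r_0n_0b$ columns for each cell, and $J=\Gamma\Gamma^TJ$.

\emph{The basis.} Choose an orthonormal eigenbasis of $H_0$ in each cell. We fix $k$, and drop it from $Q,V,\Pi,z$. Classify the eigenvectors as near or far, in such a way that near eigenvalues are within $2/b$ of $\lambda_k$, and far eigenvalues are at a distance of at least $1/b$. Approximate eigenvalues suffice for this. Let the near eigenvectors be the columns of $\Psi$, and put
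\begin{gather*}
\Pi_f=I-\Psi\Psi^T,\qquad R=b^{-1}(H_0-\lambda_k)^{-1}\Pi_f,\qquad Y=[R\Gamma,\dots,R^\ell\Gamma],\\
\tilde Y=Y(Y^TY+4^{-\ell}I)^{-1/2},\qquad Q=[\Psi,\tilde Y].
\end{gather*}
Here the inverse is taken on the far space, so $\|R\|\le1$. All these matrices are block diagonal when their columns are grouped by cells. The range of $\tilde Y$ lies in the far space and $\|\tilde Y\|\le1$, so $\|Q\|\le1$. The singular value decomposition of $Y$ shows that $\|(I-\tilde Y\tilde Y^T)Y\|\le2^{-\ell}$.

Let $\Xi=b(H-\lambda_k)\Pi$, so that $\|\Xi\|\le1/2$ and $(H_0-\lambda_k)\Pi=b^{-1}\Pi\Xi-J\Pi$. Multiplication by $bR$ gives $\Pi_f\Pi=R\Pi\Xi-bRJ\Pi$. Since $R=R\Pi_f$, this identity can be iterated, and
\[
\Pi_f\Pi=R^\ell\Pi\Xi^\ell-b\sum_{j=0}^{\ell-1}R^{j+1}\Gamma\,\Gamma^TJ\Pi\Xi^j=R^\ell\Pi\Xi^\ell+YZ,\qquad\|Z\|\le4b .
\]
As $I-QQ^T=(I-\tilde Y\tilde Y^T)\Pi_f$, we obtain $\|(I-QQ^T)\Pi\|\le(1+4b)2^{-\ell}$.

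The dimension $n_{x,k}$ is the number of columns of $Q$ in cell $x$. It exceeds the number of near eigenvectors in the cell by at most $W$. An eigenvector is near for at most nine values of $k$. The sum in \eqref{Eqn_TotalSize} is therefore at most $9n_0n^2+2W(4b+1)(n')^2\lesssim n^2$. Note that one window may contain far more than $b$ eigenvalues of a cell. This is why $\Lambda$ is kept separate in \eqref{Eqn_Network}.

\emph{The network.} Let $G=(H-z)^{-1}$ and $G_0=(H_0-z)^{-1}$, and put $V_0=I+2ib^{-1}G_0$. We have $V=I+2ib^{-1}G$ and $G=G_0-G_0JG$, and $V_0$ commutes with $\Pi_f$. Hence
\begin{equation}\label{Eqn_Woodbury}
Q^TVQ=\begin{pmatrix}\Psi^TV_0\Psi&0\\0&\tilde Y^TV_0\tilde Y\end{pmatrix}-\big(2ib^{-1}Q^TG_0\Gamma\big)\big(\Gamma^TJGQ\big).
\end{equation}
The function $(\lambda-z)^{-1}$ is bounded by $2b$ in the Bernstein ellipse with parameter $1+1/(2b)$. So $G$ differs negligibly from a polynomial $\tilde G$ in $H$ of degree $O(b\ell)$, and $\tilde G$ only couples cells at distance $O(\ell)$. Let $\iota$ be the inclusion of the coordinates which belong to the columns of $\tilde Y$, and define
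\[
\Lambda=\begin{pmatrix}\Psi^TV_0\Psi&0\\0&0\end{pmatrix},\quad
B=\big[-2ib^{-1}Q^TG_0\Gamma,\ \iota\big],\quad
E=\begin{pmatrix}\Gamma^TJ\tilde GQ\\ \tilde Y^TV_0\tilde Y\iota^T\end{pmatrix}.
\]
The matrix $\Lambda$ is diagonal, $B$ is block diagonal with at most $W$ columns for each cell, and $E$ has range $O(\ell)$. Their norms are $O(b)$. Add zero ports to reach the dimension $W$, and round the entries to $\ell$-bit numbers. By \eqref{Eqn_Woodbury}, the resulting $\cV_k=\Lambda+BE$ differs negligibly from the contraction $Q^TVQ$. It is thus a network.

\emph{The cost.} Each block of $Q,\Lambda,B,E$ depends only on a patch of $O(b^2\ell^2)$ sites. It is obtained from the eigendecomposition of $H_0$ in the cells by matrix products and a regularized inverse square root. These operations amplify errors by at most $2^{O(\ell)}$. Each block can therefore be computed to the required accuracy in time polynomial in $b$ and $\ell$.
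\end{proof}

\subsection{Proof of Theorem \ref{Thm_Main}}\label{Sub_MainProof}
Fix $k$ and drop it from $Q,V,\Pi$. For $u=\Pi v_k$, put $e^t=V^tu-Q(Q^TVQ)^tQ^Tu$. Then
\[
e^0=(I-QQ^T)u,\qquad e^t=(I-QQ^T)V^tu+QQ^TVe^{t-1}.
\]
Since $V^tu$ stays in the range of $\Pi$ and $\|QQ^TV\|\le1$, we get $|e^t|\le(t+1)\|(I-QQ^T)\Pi\|$. By Lemmas \ref{Lemma_Windows} and \ref{Lemma_Reduction}, it follows that $F(H)v$ differs negligibly from
\begin{equation}\label{Eqn_Final}
\operatorname{Re}\sum_kQ_k\sum_{t=0}^K\alpha_{kt}\,\cV_k^t\,Q_k^Tv_k .
\end{equation}

We compute the iterates in \eqref{Eqn_Final} by Lemma \ref{Lemma_Network}, with $L=\lfloor b^{1/30}\rfloor$. Its hypotheses hold since $b\le W$ and $b\le n'$. Using \eqref{Eqn_TotalSize} and $W\lesssim b$, the cost for all windows together is
\[
\lesssim\Big(\frac n{bL}+b^2\Big)b^{1+1/60}n^2\lesssim n^3b^{-1/60}+n^2b^4 .
\]
The sums over $t$ cost $\lesssim Kn^2\lesssim n^3/b$. The products with $Q_k$ and $Q_k^T$, and the constructions in Lemmas \ref{Lemma_Windows} and \ref{Lemma_Reduction}, cost $\lesssim n^2b^{C_1}$ for an absolute constant $C_1\ge4$. With $b=\lfloor n^{1/(C_1+1)}\rfloor$, the total is $\lesssim n^{3-c}$, where $c=1/(60(C_1+1))$. \qed

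\subsection{Proof of Theorem \ref{Thm_Exact}}
Choose an integer $\nu\ge1$ and a number $0<\gamma<1/(d-1)$ such that an $N\times N$ matrix can be multiplied by an $N\times N^\nu$ matrix in $O(N^{\nu+1+\gamma})$ operations. Lotti and Romani \cite{LR} proved that such a $\nu$ exists for every $\gamma>0$. Let $\beta$ be a multiple of $r$, to be chosen later, and put
\[
\theta=1-(d-1)\gamma>0,\qquad L=\beta^{1+(d-1)\nu}.
\]

\emph{The marching system.} Let $m$ be the least multiple of $\beta$ with $m\ge n$, and let $\Sigma=\{1,\dots,m\}\times\{1,\dots,n\}^{d-1}$. Extend $u^t$ and $M$ by zero outside $\cG$. Put $a_x=M_{x,x+re_1}$ if both sites lie in $\cG$, and $a_x=I$ otherwise. In the second case $u^t_{x+re_1}=0$, so this choice does not alter the equation. Introduce the tilted series
\[
y_x=\sum_{t\ge0}u_x^t\,w^{rt+x_1}.
\]
Multiply \eqref{Eqn_Leapfrog} by $w^{r(t+1)+x_1}$ and sum over $t$. This gives \eqref{Eqn_March} with $W=n_0$ and, for $x_1'<x_1+r$,
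\[
\cN_{xx'}=w^{r-1+x_1-x_1'}M_{xx'}-\delta_{xx'}w^{2r-1}I,\qquad
f_x=w^{x_1}\big(u^0_x+w^r(u^1-Mu^0)_x\big).
\]
The value $u_x^n$ is the coefficient of $w^{rn+x_1}$ in $y_x$, so $O(n)$ levels are needed.

\emph{Layers.} Let $Y_i$ be the restriction of $y$ to the planes $i\beta-r<x_1\le i\beta+r$, with zeros for $x_1\le0$. A sweep through the next $\beta$ planes has the form
\begin{equation}\label{Eqn_Layer}
Y_{i+1}=\cT_i(w)Y_i+\Phi_i .
\end{equation}
A path through this layer has at most $\beta$ steps. Hence $\cT_i$ has degree at most $2r\beta$ and transverse range at most $r\beta$, and $\Phi_i$ vanishes outside $O(\beta)$ consecutive levels. As in Remark \ref{Remark_Probe}, both are found from $O(\beta^{d-1})$ plain sweeps of the layer over $O(\beta)$ levels. For all layers this costs $O(n^d\beta^d)$.

We now run the method of Section \ref{Sec_March} with blocks of $L$ levels, and store only the $Y_i$. Cut the transverse box into cubes of side $\beta$. For each cube, $\cT_i$ has $O(1)$ nonzero blocks, each a polynomial matrix of size $N=O(\beta^{d-1})$ and degree $O(\beta)$. To evaluate \eqref{Eqn_Layer} on a block of levels, we need $Y_i$ on this block and on the $2r\beta$ levels before it. Cut these levels into $O(L/\beta)$ segments of length $\beta$. Fourier transforms of length $O(\beta)$ reduce the work for one cube to $O(\beta)$ products of an $N\times N$ matrix and an $N\times O(\beta^{(d-1)\nu})$ matrix. These cost $O(LN^{1+\gamma})=O(L\beta^{d-\theta})$. The transforms of the segments cost $O(LN\log\beta)$, which is less, and those of the $\cT_i$ are computed only once. A sweep of one block therefore costs $O(n^dL\beta^{-\theta})$.

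\emph{The total cost.} There are $O(n/L)$ sweeps for the solution, and $O(L^{d-1})$ sweeps for the matrices $P_k$. By Lemma \ref{Lemma_Paths}, the substitution \eqref{Eqn_Shoot} costs $O(n^{d-1}L^d)$ for each level. Finally, the values $u^n_x$ inside a layer depend on only $O(\beta)$ levels of $Y_i$ and $f$, so plain sweeps recover them at a cost $O(n^d\beta)$. The total is
\[
O\big(n^{d+1}\beta^{-\theta}+n^dL^d\big).
\]
Choosing $\beta$ such that $\beta^\theta L^d$ is comparable to $n$, we obtain the theorem with
\[
c_d=\frac\theta{\theta+d+d(d-1)\nu}.
\]
For $d=2,3$ we can take $\nu=1$ and $\gamma=0.372$, since the exponent of matrix multiplication is less than $2.372$ \cite{VXXZ}. This gives $c_2>0.135$ and $c_3>0.027$. \qed

\begin{Remark}\label{Remark_Integers}
Suppose that $M,u^0,u^1$ have bounded integer entries. Then the entries of $u^n$ have $O(n)$ bits, and exact time stepping costs about $n^{d+2}$ bit operations. The above algorithm can be run modulo $O(n)$ primes larger than $n$, each with $O(\log n)$ bits, with fast evaluation and interpolation in place of the Fourier transform. For large $n$, no such prime divides $\det a_x$ or a denominator in the matrix multiplication algorithm. Chinese remaindering then gives $u^n$ in $O(n^{d+2-c_d}\log^{O(1)}n)$ bit operations. We also note that the recently announced bound $9/4$ for the exponent of matrix multiplication \cite{OAI} allows $c_2=0.157$ and $c_3=0.052$.
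\end{Remark}

\section{Conclusion}\label{Sec_Concl}
We have shown that the cost $\e^{-d-1}$ of a direct simulation is not the complexity of wave propagation, even when the medium has no structure and the wave has no scale separation. There are three outcomes. a) In two dimensions the full solution can be computed, to any algebraic accuracy, in $O(\e^{-3+c/2})$ bit operations. b) In every dimension $d\ge2$ the leap-frog solution can be computed exactly with a power saving in the number of arithmetic operations. c) For general symmetric stencils in two dimensions, the best exponent lies between that of matrix multiplication and a number strictly less than three.

The constant $c$ is small, and we have not tried to optimize it. We have not obtained a power saving at fixed precision for $d\ge3$. The reduction in Lemma \ref{Lemma_Reduction} then increases the cost of a plain step by a factor $b^{d-2}$, which is more than marching recovers. This case remains open, as does the value of the best exponent in two dimensions.

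\section{Appendix}
\begin{proof}[Proof of Corollary \ref{Cor_PDE}]
Put $p=\partial_t\ue$ and $\mathbf q=(A^\e)^{1/2}\nabla\ue$. Each $\partial_t^j\ue$ solves the wave equation. Its energy norm is conserved, and is $O(\e^{-j})$ at $t=0$. In the variables $x/\e$, $t/\e$ the coefficient has bounded derivatives of all orders. Elliptic regularity for $\nabla\cdot(A^\e\nabla\partial_t^j\ue)=\partial_t^{j+2}\ue$, and induction on $|\alpha|$, then give
\begin{equation}\label{Eqn_Regularity}
\|\partial^\alpha(p,\mathbf q)(t)\|_{L^2}\le C_\alpha'\,\e^{-|\alpha|},\qquad0\le t\le T .
\end{equation}

Let $\mu=c/8$, and take a grid with mesh size $\Delta x$ comparable to $\e^{1+\mu}$. By the finite speed of propagation, we can place it on a fixed square which contains the support of the solution, with a margin. Let $\nabla_h$ be the centered difference gradient of order $2k$, and $D=(A^\e)^{1/2}\nabla_h$. The semi-discrete scheme is
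\[
p_h'=-D^T\mathbf q_h,\qquad\mathbf q_h'=Dp_h .
\]
It conserves the discrete $L^2$ norm. By \eqref{Eqn_Regularity}, Taylor's formula and the Sobolev inequality on the grid cells, its truncation error in this norm is $O(\Delta x^{2k}\e^{-2k-1})=O(\e^{2k\mu-1})$. For a large fixed $k$, the error at time $T$ is therefore $O(\e^q)$.

Choose $\tau=O(1/\Delta x)$ such that $H=\frac T\tau\left(\begin{smallmatrix}0&D^T\\D&0\end{smallmatrix}\right)$ has norm at most one. Then $(p_h,i\mathbf q_h)(T)=e^{i\tau H}(p_h,i\mathbf q_h)(0)$. On $[-2,2]$, the functions $\cos\tau\lambda$ and $\sin\tau\lambda$ are approximated within $\e^q$ by Chebyshev interpolants of degree $O(\tau)$. Their coefficients can be computed in $\tau^2\log^{O(1)}\tau$ bit operations. After a normalization, Theorem \ref{Thm_Main} applies with $r_0=k$, $n_0=3$, $n=O(1/\Delta x)$ and $\delta=\e^q$. It gives $p_h(T)$ and $\mathbf q_h(T)$, and hence also $(A^\e)^{-1/2}\mathbf q_h(T)$. The cost bound follows from $(1+\mu)(3-c)<3-c/2$.
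\end{proof}

The last proof combines a systolic array \cite{KL} with the perfect state transfer of Christandl, Datta, Ekert and Landahl \cite{CDEL}.

\begin{proof}[Proof of Theorem \ref{Thm_Lower}]
Let $X,Y$ be the two matrices, with $N$ large, and put $\kappa=N^{-3}$. Consider $2N$ lanes. The lower $N$ lanes initially carry labels $\mathsf a_1,\dots,\mathsf a_N$, and the upper ones carry $\mathsf b_1,\dots,\mathsf b_N$. In one round, exchange every adjacent pair in which an $\mathsf a$ lies directly below a $\mathsf b$. After $2N-1$ rounds, each $\mathsf a_j$ has crossed each $\mathsf b_i$ exactly once. At this crossing, combine the exchange with a rotation of the two amplitudes by the angle $\kappa X_{ij}$. This defines tridiagonal orthogonal matrices $U_N,\dots,U_{3N-2}$, one for each round. With the coordinates ordered by their labels, their product is
\[
\mathcal U=I+\kappa\begin{pmatrix}0&-X^T\\X&0\end{pmatrix}+O(\kappa^2N^2).
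\]
Put $U_j=I$ for the other $j\in\{0,\dots,4N-1\}$.

On the planes $j=0,\dots,4N$, each with $2N$ sites, define the symmetric matrix $H$ of range one by the blocks
\[
H_{j+1,j}=H_{j,j+1}^T=\mu_jU_j,\qquad\mu_j=\frac{\sqrt{(j+1)(4N-j)}}{4N},
\]
with all other blocks zero. Conjugation by $\bigoplus_jU_{j-1}\cdots U_0$ turns $H$ into $H_1\otimes I$, where $H_1$ is the tridiagonal matrix with off-diagonal entries $\mu_j$. This is a multiple of the symmetric Kac matrix. Its eigenvalues are $1-j/(2N)$, $0\le j\le4N$, and its eigenvectors are alternately even and odd under the reflection $j\mapsto4N-j$. Hence $\|H\|=1$, and $\cos(2\pi NH_1)$ is this reflection.

Let $v$ contain the columns of $Y/N$ in the lanes $\mathsf a$ of the planes $0,\dots,N-1$, and zeros elsewhere, so that $|v|\le1$. For $j<N$, plane $4N-j$ of $\cos(2\pi NH)v$ equals $\mathcal U$ applied to plane $j$ of $v$. Its lanes $\mathsf b$ therefore contain the corresponding column of $\kappa XY/N$, up to an error $O(\kappa^2N^{3/2})$. The cosine is approximated within $N^{-5}$, on $[-2,2]$, by a polynomial of degree $O(N)$ bounded by one. One call of the assumed algorithm, with $n=O(N)$, thus gives each entry of $XY$ with error $O(N^{-1/2})$, and rounding gives $XY$. The input is prepared in $N^2\log^{O(1)}N$ bit operations.
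\end{proof}

\end{document}
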